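\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\mcl}{\mathcal}
\newcommand{\frk}{\mathfrak}
\newcommand{\bdy}{\partial}

\title{Geodesic networks in Liouville quantum gravity:\\ dimensions and dependence on $\gamma$}
\author{Claude}
\date{Autonomous unpublished manuscript}

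\begin{document}
\maketitle

\begin{abstract}
For every $\gamma\in(0,2)$, we express the Hausdorff dimension of the set of pairs of points joined by a given network of $\gamma$-Liouville quantum gravity (LQG) geodesics in terms of the dimensions $s_k$ of the sets of geodesic $k$-stars. This proves formulas conjectured by Gwynne and by Dauvergne. The points joined to a typical point by two geodesics have dimension $s_2-1$, which lies strictly between $1$ and $d_\gamma-1$. Besides $27$ networks which occur for every $\gamma$, only two are possible, and their thresholds are $s_4=1$ and $s_4=3/2$. We show that for small $\gamma$ exactly $29$ networks occur. One of them is absent from the Brownian map, so the list of networks depends on $\gamma$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $h$ be a whole-plane Gaussian free field (GFF) and let $\gamma\in(0,2)$. The $\gamma$-Liouville quantum gravity (LQG) metric $D_h$ is the distance function associated with the formal metric tensor $e^{\gamma h}(dx^2+dy^2)$. It was constructed in~\cite{dddf,gm-uniqueness}. It induces the Euclidean topology and has Hausdorff dimension $d_\gamma>2$. For $\gamma=\sqrt{8/3}$ it describes the Brownian map~\cite{ms-tbm,gm-uniqueness}.

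Two typical points are joined by one geodesic, but exceptional pairs are joined by larger networks. Using confluence of geodesics~\cite{gm-confluence}, Gwynne~\cite{gwynne} proved that a typical point is joined to each other point by at most three geodesics, and that the points with exactly two form a set whose dimension lies in $[1,d_\gamma-1]$. He also bounded the number of geodesics between any two points, and identified the networks which occur densely, as Angel, Kolesnik, and Miermont~\cite{akm} had done for the Brownian map. He asked for the full list of networks and for their dimensions~\cite[Questions 1.9 and 1.10]{gwynne}, and suggested that the list is the same for all $\gamma$.

For the Brownian map, Miller and Qian~\cite{mq} reduced the possible networks to a finite list and bounded their dimensions from above. Dauvergne~\cite{dauvergne} showed that exactly $27$ networks occur in the directed landscape, and computed their dimensions from those of the sets of geodesic stars. In~\cite[Section 1.2]{dauvergne} he predicted the same formula for LQG, and observed that stars with four arms might produce further networks. Both works use exact solvability. For general $\gamma$, Bhatia and Kavvadias~\cite{bk} proved strong confluence of geodesics. Bhatia, Gwynne, and Harper~\cite{bgh} proved that the $3$-stars have dimension at least $2$ and the $2$-stars have dimension greater than $2$.

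In this paper we prove the dimension formula for every network and every $\gamma$ (Theorems~\ref{thm-cut} and~\ref{thm-network}). We also complete the classification for small $\gamma$, and find that the list is \emph{not} independent of $\gamma$ (Theorem~\ref{thm-small}).

\subsection{Main results}

We write $D=D_h$. Geodesics are length-minimizing and parametrized by length. We write $\dim$ for Hausdorff dimension with respect to $D$, or with respect to the sum metric on $\C\times\C$, and set $\dim\emptyset=0$.

A point $z$ is a \emph{$k$-star} if it is the starting point of $k$ non-trivial geodesics, called \emph{arms}, any two of which meet only at $z$. Let $T_k$ be the set of $k$-stars. By ergodicity, $s_k=s_k(\gamma):=\dim T_k$ is deterministic. In the course of the proofs we will see that
\begin{equation}\label{eqn-stars}
d_\gamma=s_1>s_2>s_3=2>s_4 .
\end{equation}
Our first result identifies the dimension which is bounded in~\cite[Theorem 1.2]{gwynne}, and shows that neither bound there is attained.

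\begin{thm}\label{thm-cut}
Almost surely, the set of points joined to $0$ by exactly two geodesics has dimension $\Delta_\gamma:=s_2-1$. Moreover, $1<\Delta_\gamma<d_\gamma-1$.
\end{thm}

The union of the geodesics from $z$ to $w\ne z$ is a finite graph (see Section~\ref{sec-confluence}), whose vertices are $z$, $w$, and the branch points. We direct its edges away from $z$. For a directed multigraph $G$, let $N(G)$ be the set of pairs $(z,w)$ for which this graph is isomorphic to $G$. We say that $G$ \emph{occurs} if $N(G)\neq\emptyset$.

\begin{defn}
A finite planar directed multigraph $G$ is \emph{admissible} if it has exactly one source and one sink, all other vertices have degree three, and removing the source and the sink (as points, keeping the open edges) leaves a forest. Its \emph{type} is $(k,l,c)$, where $k$ and $l$ are the degrees of the source and the sink, and $c$ is the number of components of the forest.
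\end{defn}

We count graphs up to isomorphism and reversal of all edges, so we may assume $k\geq l\geq c$. By Euler's formula, $G$ has $F=k+l-c-1$ independent cycles. There are $27$ admissible graphs with $k\leq3$, namely those of~\cite[Theorem 1.1]{dauvergne}. There is one graph $G_{28}$ of type $(4,3,3)$, in which four paths leave the source and two of them merge before the sink. There is one graph $G_{29}$ of type $(4,4,4)$, which consists of four parallel edges.

\begin{thm}\label{thm-network}
For each $\gamma\in(0,2)$, the following is true almost surely.
\begin{enumerate}
\item The $27$ admissible graphs with $k\leq 3$ occur. No other graph occurs, except possibly $G_{28}$ and $G_{29}$.
\item $G_{28}$ occurs if $s_4>1$ and does not if $s_4<1$. $G_{29}$ occurs if $s_4>3/2$ and does not if $s_4<3/2$.
\item If $G$ occurs and has type $(k,l,c)$, then
\begin{equation}\label{eqn-main}
\dim N(G)=s_k+s_l-(k+l-c-1).
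\end{equation}
\end{enumerate}
\end{thm}

By~\eqref{eqn-stars}, the dimensions are as follows.
\[
\begin{array}{c|cccccc}
\text{type}&(1,1,1)&(2,1,1)&(3,1,1)&(2,2,1)&(3,2,1)&(3,3,1)\\
\dim N(G)&2d_\gamma&d_\gamma+\Delta_\gamma&d_\gamma&2\Delta_\gamma&\Delta_\gamma&0\\ \hline
\text{type}&(2,2,2)&(3,2,2)&(3,3,2)&(3,3,3)&(4,3,3)&(4,4,4)\\
\dim N(G)&2\Delta_\gamma+1&\Delta_\gamma+1&1&2&s_4-1&2s_4-3
\end{array}
\]
The upper half of the table contains the six formulas conjectured in~\cite[(1.6)]{gwynne}. Counting directed paths in each graph shows that the pairs joined by exactly $1,\dots,9$ geodesics have dimensions
\[
2d_\gamma,\quad d_\gamma+\Delta_\gamma,\quad\max\{d_\gamma,2\Delta_\gamma\},\quad2\Delta_\gamma,\quad\Delta_\gamma,\quad\Delta_\gamma,\quad0,\quad0,\quad0,
\]
and that there are no other pairs. For $\gamma=\sqrt{8/3}$ this is~\cite[Theorem 1.6]{mq}.

\begin{thm}\label{thm-small}
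There exists $\gamma_0>0$ such that for each $\gamma\in(0,\gamma_0)$, a.s.\ exactly $29$ networks occur. In particular, there are pairs of points joined by four geodesics which are disjoint except for their endpoints. The dimensions of $N(G_{28})$ and $N(G_{29})$ tend to $1$ as $\gamma\to0$.
\end{thm}

For $\gamma=\sqrt{8/3}$ we have $s_4=1$~\cite{mq,legall}, so $G_{29}$ does not occur. Hence the list of networks depends on $\gamma$.

As in~\cite{dauvergne}, we view a network as a pair of stars whose arm lengths satisfy $F$ linear equations. The main difficulty is to show that each equation lowers the dimension by exactly one, without knowing the probability of any arm event. In Section~\ref{sec-stars} we identify $s_k$ with a first moment exponent and prove strict inequalities between such exponents. In Section~\ref{sec-trans} we prove a transversality estimate for the arm lengths. Section~\ref{sec-network} contains the proofs of Theorems~\ref{thm-cut} and~\ref{thm-network}, and Section~\ref{sec-small} that of Theorem~\ref{thm-small}. The method of perturbing $h$ by bump functions along geodesics, which we use throughout, comes from~\cite{gwynne}.

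\subsection{Open problems}

Theorem~\ref{thm-network} does not decide the two cases of equality, and we do not compute $s_2$ or $s_4$.

\begin{ques}
Can $G_{28}$ occur when $s_4=1$, or $G_{29}$ when $s_4=3/2$?
\end{ques}

\begin{ques}
Is $s_4$ strictly decreasing in $\gamma$? If so, then $G_{28}$ occurs for all $\gamma<\sqrt{8/3}$ and for no $\gamma>\sqrt{8/3}$.
\end{ques}

\section{Preliminaries}

\subsection{Basic notation}

Open Euclidean balls are denoted by $B_r(z)$ and open $D$-balls by $\mcl B_r(z)$. We set $A_{a,b}(z):=\{u:e^{-b}<|u-z|<e^{-a}\}$, and omit $z$ from the notation when $z=0$. A path \emph{crosses} an annulus if it joins the two boundary circles. A loop in the annulus goes \emph{around} it if it separates them.

For an open set $U$, $D_U$ is the internal metric on $U$. A \emph{$U$-geodesic} is a path which lies in $U$, except possibly for its endpoints, and whose compact subpaths in $U$ are $D_U$-geodesics. A disk is \emph{rational} if its center and radius are. All $\sigma$-algebras are completed.

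\subsection{The GFF and the LQG metric}

Let $\xi:=\gamma/d_\gamma$ and $Q:=2/\gamma+\gamma/2$. We use the following properties of $D_h$ from~\cite{gm-uniqueness,dfgps}. It is a boundedly compact length metric, and $D_U$ is determined by $h|_U$. Adding a continuous function $\phi$ to $h$ multiplies the length element by $e^{\xi\phi}$ (Weyl scaling). Finally, $D_h(au+b,av+b)=D_{h(a\cdot+b)+Q\log|a|}(u,v)$.

Let $h_r(z)$ be the circle average. Our results do not depend on the additive constant, and we take $h_1(0)$ to be a standard Gaussian independent of $h-h_1(0)$. Then $h$ and $h+\phi$ have equivalent laws for every $\phi\in C_c^\infty(\C)$. For a functional $X\geq0$ of the field modulo constants,
\begin{equation}\label{eqn-cm}
\E X(h+\phi)=\E\big[X(h)\exp\big((h,\phi)_\nabla-\|\phi\|_\nabla^2/2\big)\big].
\end{equation}
The joint law of the restrictions of $h$ to two disks with disjoint closures is equivalent to the product of its marginals. Viewed each modulo constants, these restrictions become independent in total variation as the ratio of the distance to the radii tends to infinity. The field modulo constants is ergodic under translations, and under dilations.

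We fix a countable set $\mcl D\subset C_c^\infty(\C)$ such that each continuous, compactly supported $g\geq0$ is a uniform limit of functions $\phi\in\mcl D$ with $0\leq\phi\leq g$. The typical $D$-size of $B_{e^{-n}}(z)$ is
\[
S_n(z):=\exp\big(-\xi Qn+\xi(h_{e^{-n}}(z)-h_1(z))\big).
\]

\begin{lem}\label{lem-reg}
For each $\zeta>0$ there exists $a>0$ such that a.s., for all large $n$ and locally uniformly in $z$, the following is true.
\begin{enumerate}[(i)]
\item $S_n(z)\leq e^{-(\xi(Q-2)-\zeta)n}$. If $|z-z'|\leq e^{2-n}$ and $n\leq n'\leq(1+a)n$, then $e^{-\zeta n}\leq S_{n'}(z')/S_n(z)\leq e^{\zeta n}$.
\item The distance across $A_{n,n+1}(z)$ is at least $e^{-\zeta n}S_n(z)$, and some loop around it has length at most $e^{\zeta n}S_n(z)$.
\item If $|z-z'|\leq e^{-n}$, then $D(z,z')\leq\sum_{i\geq n}e^{\zeta i}(S_i(z)+S_i(z'))$.
\end{enumerate}
\end{lem}
\begin{proof}
The logarithms of the two quantities in (i) are Gaussian, with variances $\xi^2n$ and $O(1+an)$. So (i) follows from a union bound over a lattice and the usual continuity estimate for circle averages. By~\cite[Proposition 3.1]{dfgps}, the normalized distances across and around an annulus of fixed shape have superpolynomial tails at $0$ and at $\infty$. A union bound over a lattice of mesh $e^{-n}/100$ gives (ii), along with the same upper bound for crossings. Joining loops and crossings at consecutive scales gives (iii).
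\end{proof}

The next lemma is~\cite[Lemma 3.1]{gm-local}, applied to each residue class modulo a large integer.

\begin{lem}\label{lem-scales}
Let $a<b$ and $C,\theta>0$. There exist $p<1$ and $C'>0$ with the following property. Let $\mcl G_0$ be an event determined by $h|_{A_{a,b}}$ modulo constants, with $\P[\mcl G_0]\geq p$, and let $\mcl G_j$ be the same event for $h(e^{-j}\cdot)$. Then the probability that more than $\theta n$ of $\mcl G_0,\dots,\mcl G_{n-1}$ fail is at most $C'e^{-Cn}$.
\end{lem}

\subsection{Confluence of geodesics}\label{sec-confluence}

The following are Theorem 2 and Propositions 4--6 of~\cite{bk}.

\begin{thm}[Strong confluence]\label{thm-bk}
Almost surely, the following holds for every geodesic $P:[0,T]\to\C$, every $\ep>0$, and all $0<s<t<T$.
\begin{enumerate}[(a)]
\item If geodesics $P_n$ converge to $P$ in the Hausdorff sense, then for large $n$ the ranges of $P_n$ and $P$ agree outside $\mcl B_\ep(P(0))\cup\mcl B_\ep(P(T))$.
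\item $P|_{[s,t]}$ is the only geodesic between its endpoints.
\item Every geodesic between points close enough to $P(s)$ and $P(t)$ contains $P([s+\ep,t-\ep])$.
\end{enumerate}
Moreover, the union of the interiors of all geodesics has dimension $1$.
\end{thm}

We also use the following a.s.\ statements from~\cite[Lemmas 1.1 and 1.6, Theorems 1.5 and 1.7]{gwynne}. Two rational points are joined by a unique geodesic. Each proper initial segment of a geodesic from a rational point is the unique geodesic between its endpoints. The origin has degree one in the network joining it to any other point. The graph of type $(3,1,1)$ occurs. Any two points are joined by finitely many geodesics.

By Theorem~\ref{thm-bk}(b), two geodesics from $z$ to $w$ agree on a possibly empty subinterval of $(0,D(z,w))$. So each network is a finite graph, and its directed paths from $z$ to $w$ are exactly the geodesics.

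\begin{lem}\label{lem-trace}
Let $U$ be bounded and open and let $K\subset U$ be compact. Call the intersection of $K$ with a union of $U$-geodesics, each having both endpoints on $\bdy U$, a \emph{trace on $K$}. Almost surely, there are finitely many traces on $K$, and each is compact.
\end{lem}
\begin{proof}
Let $10r<D(K,\bdy U)$ and $y\in K$. If such a $U$-geodesic meets $\ol{\mcl B_r(y)}$, then it does so within a subpath which is a $D$-geodesic of length $6r$ with midpoint in $\ol{\mcl B_r(y)}$. Geodesics of this form make up a compact family. By Theorem~\ref{thm-bk}(a), the intersection with $\ol{\mcl B_r(y)}$ is locally constant on this family, so it takes finitely many values. Now cover $K$ by finitely many such balls.
\end{proof}

The next lemma lets us force geodesics through prescribed segments by raising the field elsewhere. Let $Y$ be compact and let $U$ be open. A \emph{gate} of $Y$ in $U$ is a geodesic $P:[-4r,4r]\to\C$ such that, with $m=P(0)$,
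\[
\ol{\mcl B_{4r}(m)}\subset U\quad\text{and}\quad Y\cap\ol{\mcl B_{4r}(m)}=P\cup\ol{\mcl B_r(m)}.
\]
Its \emph{center} is $m$ and its \emph{core} is $P([-r/8,r/8])$. A path \emph{passes} the gate if it has a subpath in $\mcl B_{4r}(m)$ joining $P(-3r)$ and $P(3r)$.

\begin{lem}\label{lem-gate}
Almost surely, the following is true for all $Y$ and $U$. Let $\phi_n\geq0$ be continuous, with $\sup_n\sup_U|\phi_n-nD(\cdot,Y)|<\infty$. Let $\Gamma_n$ be $U$-geodesics for $h+\phi_n$, with bounded $D_{h+\phi_n}$-lengths. Suppose that, parametrized by $D$-length, they converge uniformly to a non-constant path $\Gamma\subset U$. Then $\Gamma\subset Y$. If $\Gamma$ passes a gate and each $\phi_n$ vanishes on $Y\cap\mcl B_{4r}(m)$, then the corresponding subpath of $\Gamma_n$ contains the core for large $n$.
\end{lem}
\begin{proof}
If $\Gamma\not\subset Y$, then the lengths tend to infinity by Weyl scaling. So we can choose positive $\ep_n\to0$ with $D(\cdot,Y)\leq\ep_n$ on $\Gamma_n$.

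When $\Gamma$ passes the gate it visits $P(-2r)$ and $P(2r)$. Every time interval of length $\ep_n^{1/2}$ contains a point of $\Gamma_n$ where $e^{\xi\phi_n}=O(\ep_n^{-1/2})$. Choose such points $u_n\to P(-2r)$ and $v_n\to P(2r)$. Along a shortest $D$-path from $u_n$ to $Y$ we have $\phi_n\leq\phi_n(u_n)+O(1)$. So this path has $D_{h+\phi_n}$-length $O(\ep_n^{1/2})$, and the same is true for $v_n$. Comparing with $P$, we see that the part of $\Gamma_n$ between $u_n$ and $v_n$ has length at most $4r+o(1)$. By Theorem~\ref{thm-bk}(b) it converges to $P|_{[-2r,2r]}$.

The subpath which converges to $P|_{[-r/4,r/4]}$ is a $D$-geodesic for large $n$, because the $D$-geodesics between its endpoints lie in $\mcl B_r(m)$, where $\phi_n=0$. We conclude by Theorem~\ref{thm-bk}(a).
\end{proof}

\section{Exponents for geodesic stars}\label{sec-stars}

It is useful to allow some pairs of arms to form a geodesic together. A \emph{pattern} is a simple graph $H$ on $\{1,\dots,k\}$. Let $T_H$ be the set of $k$-stars with arms $P_1,\dots,P_k$ such that $D(P_i(t),P_j(t'))=t+t'$ for each edge $ij$ of $H$ and all $t,t'$. If $H$ has no edges then $T_H=T_k$.

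Let $E_{a,b}(z)$ be the event that $A=A_{a,b}(z)$ is crossed, from inside to outside, by $A$-geodesics $P_1,\dots,P_k$ with disjoint interiors, such that $D_A(P_i(t),P_j(t'))\geq t+t'$ for each edge $ij$ and all interior times $t,t'$. We again call these paths arms, and we let $E_{a,b}(z)$ be the sure event if $b\leq a$. The event is determined by $h|_A$ modulo constants. It implies the corresponding event for each sub-annulus, concentric or not, which separates the boundary circles of $A$. For $s\in\R$, define
\begin{gather*}
W_{a,b}(z):=e^{2(b-a)}\Big(\frac{S_b(z)}{S_a(z)}\Big)^s\1_{E_{a,b}(z)},\\
Z(n):=\E W_{0,n},\qquad\psi(s)=\psi_H(s):=\limsup_{n\to\infty}\frac{\log Z(n)}n .
\end{gather*}
Then $W_{a,c}\leq W_{a,b}W_{b,c}$, and $W_{a,b}(z)$ has the law of $W_{0,b-a}$.

The function $\psi$ is convex and at most $2-\xi Qs+\xi^2s^2/2$. This bound vanishes at $d_\gamma$ and is negative on $(d_\gamma,Q/\xi]$. So if $\psi(0)\geq0$, then $\psi$ has a unique zero $\sigma_H$ in $[0,d_\gamma]$. It is positive on $[0,\sigma_H)$ and negative on $(\sigma_H,Q/\xi]$.

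\subsection{The first moment determines the dimension}

\begin{prop}\label{prop-dim}
If $\psi_H(0)<0$, then a.s.\ $T_H=\emptyset$. Otherwise, a.s.\ $\dim T_H=\sigma_H$, and $T_H$ is a countable union of sets of upper Minkowski dimension at most $\sigma_H$.
\end{prop}

A second moment argument usually requires gluing arms across scales. We avoid this by working along values of $n$ at which $e^{-\lambda n}Z(n)$ sets a record, so that only upper bounds are needed.

\begin{lem}\label{lem-closed}
Almost surely, if $z_m\to z$ and $E_{0,m}(z_m)$ occurs for infinitely many $m$, then $z\in T_H$.
\end{lem}
\begin{proof}
Start each arm at its last visit to $\bdy B_{e^{1-m}}(z_m)$, and stop it after a fixed small length. A path through the hole of $A_{0,m}(z_m)$ can be diverted along a loop around $A_{m-1,m}(z_m)$, whose length tends to zero by Lemma~\ref{lem-reg}. So on these pieces the internal metric exceeds $D$ by $o(1)$. Along a subsequence they therefore converge to geodesics from $z$ which satisfy the equalities prescribed by $H$. Short subpaths away from $z$ are $D$-geodesics. By Theorem~\ref{thm-bk}(a), each interior point of a limit lies on the corresponding arm for large $m$. Hence the limits have disjoint interiors.
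\end{proof}

\begin{lem}\label{lem-inner}
Let $\mcl F$ be generated by $h$ outside $B_{e^{-j}}(z)$, modulo constants. For each $p\geq1$ there is a constant $C_p$, not depending on $z,j,n$, such that
\[
\big\|\E[W_{j,j+n}(z)\mid\mcl F]\big\|_p\leq C_p\max_{i\leq n}Z(i).
\]
\end{lem}
\begin{proof}
Take $z=0$ and $j=0$. In the unit disk write $h=\mathring h+f$ modulo constants, where $\mathring h$ is a zero-boundary GFF independent of $\mcl F$ and $f$ is harmonic with $f(0)=0$. The variable $\Theta:=\sup_{B_{1/2}}|f|$ has a Gaussian tail.

Let $g$ be the product of $f$ with a radial cutoff equal to $1$ on $B_{1/2}$. By~\eqref{eqn-cm} for $\mathring h$ and the bound $\cosh\geq1$, the average of the two expectations $\E[W_{i,n}(\mathring h\pm g)\mid g]$ is at least $e^{-\|g\|_\nabla^2/2}\E W_{i,n}(\mathring h)$. Since $g$ has a symmetric law,
\begin{equation}\label{eqn-zero-bdy}
\E W_{i,n}(\mathring h)\leq CZ(n-i),\qquad1\leq i\leq n .
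\end{equation}

Fix an integer $b\geq2$. Let $(\chi_i)_{i\in\Z}$ be a radial partition of unity consisting of dilates of one function, with $\chi_i$ supported in $A_{i-1,i+1}$. Put $f_i:=\chi_if$, so that $\|f_i\|_\nabla\leq C\Theta e^{-i}$ for $i\geq b$. The functional $X:=e^{2n}S_n^s\1_{E_{b,n}}\geq W_{0,n}$ takes the same value at $\mathring h+f$ and at $\mathring h+\sum_{i\geq b}f_i$. With $p_i:=2^{i-b+1}$,~\eqref{eqn-cm} and H\"older's inequality give
\[
\E[W_{0,n}\mid\mcl F]\leq\prod_{i\geq b}\E\big[X(\mathring h)e^{p_i(\mathring h,f_i)_\nabla}\,\big|\,f\big]^{1/p_i}.
\]
In the $i$th factor put $i':=\min\{i+1,n\}$ and use $X\leq e^{2i'}S_{i'}^sW_{i',n}$. Given $f$, the Gaussian pair $(\log S_{i'},(\mathring h,f_i)_\nabla)$ is independent of $W_{i',n}(\mathring h)$. Indeed, if $i'<n$ then both coordinates are, up to constants, Dirichlet pairings with functions which are constant on $B_{e^{-i'}}$. By~\eqref{eqn-zero-bdy}, the $i$th expectation is at most $\exp(Ci+p_i^2\|f_i\|_\nabla^2)Z(n-i')$. Therefore
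\[
\E[W_{0,n}\mid\mcl F]\leq C_b\exp(C\Theta^2e^{-2b})\max_{i\leq n}Z(i),
\]
with $C$ independent of $b$. The exponential is in $L^p$ if $b$ is large.
\end{proof}

Now fix $s\in(0,d_\gamma]$ with $\psi=\psi(s)>0$, and fix $\lambda\in(3\psi/4,\psi)$. Call $m$ a \emph{record} if $e^{-\lambda m}Z(m)\geq e^{-\lambda n}Z(n)$ for all $n\leq m$. There are infinitely many records. Let $m$ be one, and let $j,j'\leq m$. Suppose that $B_{e^{-j}}(z)$ and $B_{e^{-j'}}(z')$ are disjoint, and that $X\geq0$ is determined by the field outside them, modulo constants. By the Markov property, Lemma~\ref{lem-inner}, and H\"older's inequality, for every $q>1$,
\begin{equation}\label{eqn-two-disk}
\E\big[XW_{j,m}(z)W_{j',m}(z')\big]\leq C_q\|X\|_q\,e^{-\lambda(j+j')}Z(m)^2 .
\end{equation}
The analogous bound holds for one disk.

We apply this to $\widehat W_j(z):=e^{2j}S_j(z)^s\1_{E_{0,j-2}(z)}\geq W_{0,j}(z)$. Its mean is a constant times $Z(j-2)$ and its $L^2$ norm is $e^{O(j)}$. By interpolation, for $q$ close to $1$,
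\begin{equation}\label{eqn-outer}
\|\widehat W_j(z)\|_q=O(e^{9\psi j/8}).
\end{equation}
Say that a pair $(z,z')$ has \emph{depth} $j$ if $2e^{-j}<|z-z'|<6e^{-j}$. Each pair of distinct points of $K_0:=\ol{B_{1/100}}$ has at least one depth. For a pair of depth $j$, $\widehat W_j(z)$ is determined by the field outside $B_{e^{-j}}(z)\cup B_{e^{-j}}(z')$.

\begin{lem}\label{lem-measure}
Let $\mu_m(dz):=Z(m)^{-1}W_{0,m}(z)\,dz$ on $K_0$. Along a sequence of records, $(h,\mu_m)$ converges in law to a pair $(h,\mu)$. The measure $\mu$ is carried by $T_H$, is non-zero with positive probability, has no atoms, and a.s.\ satisfies $\iint D(z,z')^{-s}\,d\mu\,d\mu<\infty$.
\end{lem}

Since the law of $h$ is fixed, the convergence is stable. Hence, by~\cite{balder},
\begin{equation}\label{eqn-lsc}
\E X(h,\mu)\leq\liminf_m\E X(h,\mu_m)
\end{equation}
for every measurable $X\geq0$ which is lower semicontinuous in its second argument.

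\begin{proof}[Proof of Lemma~\ref{lem-measure}]
The mean of $\mu_m(K_0)$ is the area of $K_0$, which gives tightness. For $j<m$, let $I_{j,m}$ be the $\mu_m\otimes\mu_m$-integral of $S_j(z')^{-s}$ over the pairs of depth $j$. Define $I_{m,m}$ in the same way, using all pairs with $|z-z'|<6e^{-m}$. We have
\begin{equation}\label{eqn-split}
W_{0,m}(z)W_{0,m}(z')S_j(z')^{-s}\leq e^{2j}\,\widehat W_j(z)\,W_{j,m}(z)W_{j,m}(z'),
\end{equation}
and the domain of integration has volume $O(e^{-2j})$. By~\eqref{eqn-two-disk} and~\eqref{eqn-outer}, $\E I_{j,m}=O(e^{-3\psi j/8})$ for $j<m$. Directly, $\E I_{m,m}=O(1/Z(m))=O(e^{-\lambda m})$.

Let $M:=\sup_{j\geq0,z\in K_0}S_j(z)^s$. Summing over lattice cells gives $\E\sup_{z\in K_0}S_j(z)^{Q/\xi}\leq e^{(2-Q^2/2+o(1))j}$. Since $Q>2$ and $s<Q/\xi$, $M$ has a finite moment of order greater than one. As $\mu_m(K_0)^2\leq M\sum_jI_{j,m}$, H\"older's inequality shows that $\mu_m(K_0)$ is bounded in $L^{1+\ep}$ for some $\ep>0$. Thus $\E\mu(K_0)>0$.

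The $\mu_m\otimes\mu_m$-mass of $\{|z-z'|<e^{-n}\}$ is at most $M\sum_{j\geq n}I_{j,m}$, so $\mu$ has no atoms. The energy bound follows from~\eqref{eqn-lsc}, the bound on $\E I_{j,m}$, and Lemma~\ref{lem-reg}(ii) with small $\zeta$. Finally, by~\eqref{eqn-lsc}, $\mu$ is carried by the closure of $\{z:E_{0,n}(z)\text{ occurs}\}$ for each $n$. By Lemma~\ref{lem-closed} it is carried by $T_H$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-dim}]
Lemma~\ref{lem-measure}, Frostman's criterion, and ergodicity give $\dim T_H\geq\sigma_H$.

For the upper bound, let $s\geq0$ satisfy $\psi(s)<0$. The set $T_H$ is covered by countably many sets of the form $T=\{z\in K:E_{a,b}(z)\text{ occurs for all }b\}$, with $K$ compact and $a\in\mathbb N$. Let $\mcl Y_n$ be the set of $y\in e^{-n-3}\Z^2$ within distance $1$ of $K$ for which $E_{a+1,n}(y)$ occurs. Since $S_{a+1}(y)$ is independent of $W_{a+1,n}(y)$, for small $\zeta$ the sum
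\begin{equation}\label{eqn-cover}
\sum_n\sum_{y\in\mcl Y_n}\big(e^{3\zeta n}S_n(y)\big)^s
\end{equation}
has finite mean. For $z\in T$ and large $n$, a nearest lattice point to $z$ is in $\mcl Y_n$. If $s=0$, it follows that $T=\emptyset$.

Otherwise, given a small $\delta>0$ and $z\in T$, let $n$ be the largest integer with $e^{2\zeta n}S_n(z)>\delta$, and let $y\in\mcl Y_n$ be nearest to $z$. By Lemma~\ref{lem-reg}(iii), the points with a given $(n,y)$ form a set of diameter $O(\delta)$. By Lemma~\ref{lem-reg}(i), this $(n,y)$ contributes at least $\delta^s$ to~\eqref{eqn-cover}. So $T$ is covered by $O(\delta^{-s})$ sets of diameter $O(\delta)$.
\end{proof}

\subsection{Removing an arm increases the exponent}

\begin{prop}\label{prop-strict}
Let $H$ have $k+1\geq2$ vertices and let $H'$ be obtained by deleting one of them. If $s\in[0,d_\gamma]$ and $\psi_H(s)\geq0$, then $\psi_{H'}(s)>\psi_H(s)$.
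\end{prop}

We will block the extra arm at a small proportion of the scales, in such a way that these scales can be recovered from the new field. This kind of counting is familiar from Kesten's pattern theorem~\cite{kesten}.

\begin{proof}
Take $h_1(0)=0$, and let $E_{0,n}$ and $Z(n)$ refer to $H$.
\medskip

\noindent\textit{Step 1: many annuli are crossed only once.}
The contribution of $\{S_n>e^{-\alpha n}\}$ to $Z(n)$ is at most $e^{2n+\alpha nQ/\xi}\E S_n^{Q/\xi}$, which decays exponentially for small $\alpha>0$. By Cauchy--Schwarz, the same holds for any event of probability $O(e^{-Cn})$ with $C$ large. Since $\psi_H(s)\geq0$, we may discard finitely many such events. We thus assume that $S_n\leq e^{-\alpha n}$ and $\sum_{i<n}\log^2(S_{i+1}/S_i)\leq C_0n$.

For fixed $L$ and large $n$, the numbers $y_j:=\log(S_j/S_{j+L})$ then satisfy $\sum_jy_j\geq(1-o(1))\alpha Ln$ and $\sum_jy_j^2\leq C_0L^2n$. By Cauchy--Schwarz, $y_j\geq\alpha L/3$ for at least $6\theta n$ values of $j$, where $\theta:=\alpha^2/(24C_0)$ does not depend on $L$.

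Call $j$ \emph{regular} if the distance across $A_{j,j+1}$ is at least $S_j/C_1$ and some loop around it has length at most $C_1S_j$. By Lemma~\ref{lem-scales}, for large $C_1$ we may assume that at most $\theta n$ indices are not regular. Fix $L$ with $e^{\alpha L/3}>C_1^2$. For at least $4\theta n$ values of $j$, some loop around $A_{j+L,j+L+1}$ is then shorter than the distance across $A_{j,j+1}$. For such $j$, each arm crosses $A_{j,j+L+1}$ exactly once. Indeed, otherwise it would cross $A_{j,j+1}$ between two visits to the loop.
\medskip

\noindent\textit{Step 2: blocking the extra arm.}
Let $U_j:=A_{j-2,j+L+3}$ and $K_j:=\ol{A_{j-1,j+L+2}}$, for $2\leq j\leq n-L-3$. Say that $j$ is \emph{blocked} for a field if $U_j$ is not crossed by $k+1$ $U_j$-geodesics with disjoint interiors. Say that $\phi$ \emph{blocks around} a set $X$ if $\phi\geq0$ is supported in $K_j$, vanishes on $X$, and $j$ is blocked for $h+\phi$.

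Suppose that $E_{0,n}$ occurs and $j$ is as in Step 1. Let $X$ be the trace on $K_j$ of the $k$ arms indexed by $H'$. We claim that some element of $\mcl D_j:=\{\phi(e^j\cdot):\phi\in\mcl D\}$ blocks around $X$.

Form $Y$ by adding to $X$ a small closed $D$-ball on each of the $k$ crossings of $A_{j,j+L+1}$, so that each crossing carries a gate in this annulus. Let $\chi\geq0$ be a cutoff supported in $K_j$ and equal to $1$ on a neighborhood $U$ of $\ol{A_{j,j+L+1}}$. Choose $\phi_i\in\mcl D_j$ with $0\leq\phi_i\leq i\chi D(\cdot,Y)\leq\phi_i+1$. If the claim fails, then for each $i$ some $U_j$-geodesic for $h+\phi_i$ crosses $U_j$ and misses all $k$ gate centers. Take a subpath $\Gamma_i$ crossing $\ol{A_{j,j+L+1}}$. Its length is bounded in $i$, by comparison with a route along an arm and two fixed loops around $A_{j-2,j-1}$ and $A_{j+L+2,j+L+3}$. By Lemma~\ref{lem-gate}, a subsequential limit crosses the annulus within $Y$. It must follow one of the $k$ crossings, so it passes a gate. This contradicts Lemma~\ref{lem-gate}, and proves the claim.

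By Lemma~\ref{lem-trace}, the following event has probability as close to one as we like if $N$, and then $N'$, is large. Each trace on $K_j$ around which some element of $\mcl D_j$ blocks has such an element $\phi$ among the first $N$, with $|(h,\phi)_\nabla|\leq N'$. This event is determined by $h|_{U_j}$ modulo constants. By Lemma~\ref{lem-scales}, we may assume that it fails for at most $\theta n$ values of $j$. Call $j$ \emph{usable} if it is as in Step 1 and this event occurs.
\medskip

\noindent\textit{Step 3: counting.}
Some residue class modulo $L+5$ contains at least $\theta'n$ usable indices, where $\theta':=\theta/(L+5)$. At the cost of a constant factor we fix this class. Its annuli $U_j$ are disjoint. Let $\widetilde Z(n)$ be the contribution to $Z(n)$ of the fields which remain.

For a subset $J$ of the class, let $E'_J$ be the event that the arm event for $H'$ occurs in $A_{0,n}$ and that $J$ is exactly the set of blocked indices in the class. These events are disjoint. Suppose $J$ consists of usable indices, and let $\phi$ be the sum of the corresponding blocking functions. Then $h+\phi\in E_J'$. Indeed, the $k$ retained arms keep their lengths, no distance decreases, and the field is unchanged in the other annuli of the class. Also $S_n$ is unchanged. There are at most $N^{|J|}$ choices of $\phi$, and for each of them the density in~\eqref{eqn-cm} is $e^{O(|J|)}$ on the event in question. Summing over all $J$ of size $\lfloor\delta n\rfloor$ gives
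\[
\binom{\lfloor\theta'n\rfloor}{\lfloor\delta n\rfloor}\widetilde Z(n)\leq C^{\delta n}\sum_Je^{2n}\E\big[S_n^s\1_{E'_J}\big]\leq C^{\delta n}Z_{H'}(n),
\]
where $C$ does not depend on $\delta$. Hence $\psi_{H'}(s)\geq\psi_H(s)+\delta\log(\theta'/(C\delta))$, and we take $\delta$ small.
\end{proof}

\begin{cor}\label{cor-strict}
If $s_{k+1}>0$, then $s_k>s_{k+1}$. Almost surely, in every geodesic network all vertices other than the two endpoints have degree three.
\end{cor}
\begin{proof}
The first statement follows from Propositions~\ref{prop-dim} and~\ref{prop-strict}. For the second, let $H'$ be the path with three vertices. By Theorem~\ref{thm-bk}(c), each point of $T_{H'}$ is an endpoint of the intersection of two geodesics between rational points. Such an intersection is connected, by uniqueness. So $T_{H'}$ is countable, and $\psi_{H'}(0)\leq0$ by Proposition~\ref{prop-dim}. Let $H$ be $H'$ together with an isolated vertex. Proposition~\ref{prop-strict} forces $\psi_H(0)<0$, so $T_H=\emptyset$. An interior vertex of degree at least four would belong to $T_H$, since each incoming edge forms a geodesic with each outgoing edge.
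\end{proof}

\section{Transversality of arm lengths}\label{sec-trans}

A \emph{$k$-chart} consists of a rational disk $B$ and rational points $x_1,\dots,x_k$. Its \emph{domain} $\Sigma$ is the set of $z\in B$ such that, for each $i$, $0<D(z,x_i)<D(z,\bdy B)$ and the geodesic from $z$ to $x_i$ is unique, and such that any two of these geodesics meet only at $z$. We set
\[
\Phi(z):=(D(z,x_1),\dots,D(z,x_k)).
\]
This map is Lipschitz. The set $\Sigma$, the arms of its points, and $\Phi|_\Sigma$ are determined by $h|_B$. Differences of such distances are also the main tool in~\cite{bgh}.

Almost surely, each $z\in T_k$ is in the domain of some chart. To see this, let $P:[0,T]\to\C$ be an arm. By Theorem~\ref{thm-bk}(b), each of the finitely many other geodesics from $z$ to $P(T/2)$ is disjoint from $P$ on an initial open interval of times. So $P|_{[0,t]}$ is the unique geodesic between its endpoints for small $t$. If $x$ is rational and close to $P(t)$, then every geodesic from $z$ to $x$ is close to $P|_{[0,t]}$, and contains $P(t/2)$ by Theorem~\ref{thm-bk}(a). Its parts before and after $P(t/2)$ are both unique, the latter because $x$ is rational. Doing this for each arm gives a chart.

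\subsection{The two-point estimate}

\begin{prop}\label{prop-trans}
Let $1<s<s_k$, and fix a cyclic order of $\{1,\dots,k\}$. There exist a $k$-chart, a random finite non-atomic measure $\nu$ on $\Sigma$, and a random function $\rho$ with $0<\rho(z,z')\leq D(z,z')$ for $\nu\otimes\nu$-a.e.\ pair, such that the following is true. The measure $\nu$ is non-zero with positive probability, and the arms of $\nu$-a.e.\ point are in the given cyclic order. For each $F\geq0$ and each linear surjection $\pi:\R^k\to\R^F$, there exists $C>0$ such that
\begin{equation}\label{eqn-trans}
\E\iint\rho(z,z')^{F-s}\,\1\{|\pi(\Phi(z)-\Phi(z'))-v|<\delta\}\,d\nu\,d\nu\leq C\delta^F,\qquad\forall v\in\R^F,\ \delta>0 .
\end{equation}
\end{prop}

The idea is to vary the lengths of the arms of $z$ independently, using bump functions which the arms of $z'$ do not meet.

\begin{proof}
Use the pattern with no edges, so that $\psi=\psi(s)>0$. Choose $\zeta\in(0,1/3)$ with $(6s+4k+4)\zeta<\psi/4$. Choose $a\in(0,\zeta)$ such that Lemma~\ref{lem-reg} holds with $3a$ in place of $a$. Choose $\lambda\in(3\psi/4,\psi)$ with $\lambda(1+a)>\psi$, and let $\mu$ be as in Lemma~\ref{lem-measure}. For $j\in\mathbb N$, put $j_i:=\lfloor(1+ia)j\rfloor$ and $r:=e^{-j_3}$.
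\medskip

\noindent\textit{Step 1: long geodesics do not pass close to $\mu$-typical points.}
Use a superscript $*$ for the pattern consisting of a single edge. Its set $T_H$ is the union of the interiors of geodesics. By Theorem~\ref{thm-bk} and Proposition~\ref{prop-dim}, $\psi^*(s)<0$.

Let $O_j$ be the open $e^{-j_1-2}$-neighborhood of $\{z:E^*_{j,j_1}(z)\text{ occurs}\}$. For $z\in O_j$,
\[
W_{0,m}(z)\leq XW_{j_1-1,m}(z),\quad\text{where}\quad X:=W_{0,j+1}(z)W^*_{j+1,j_1-1}(z).
\]
By Lemma~\ref{lem-inner} for $W^*$, H\"older's inequality, and interpolation, $\E X\leq e^{(\psi+o(1))j}$. Interpolating again, for each $\ep>0$ there exists $q>1$ with $\|X\|_q=O(e^{(\psi+\ep)j})$. The one-disk form of~\eqref{eqn-two-disk} and~\eqref{eqn-lsc} give $\E\mu(O_j)=O(e^{(\psi+\ep-\lambda(1+a))j})$. This is summable for small $\ep$. So for $\mu$-a.e.\ $z$ and all large $j$,
\begin{equation}\label{eqn-avoid}
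\text{no geodesic with both endpoints outside $B_{e^{-j}}(z)$ meets $\ol{B_{e^{-j_1}}(z)}$.}
\end{equation}

\noindent\textit{Step 2: the arms are separated.}
By Lemma~\ref{lem-trace} with $U=A_{0,3}$, with probability tending to one as $\ep\to0$, any two disjoint traces on $\ol{A_{1,2}}$ are at Euclidean distance at least $\ep$. Apply Lemma~\ref{lem-scales} and take a union bound over $e^{-j_2-3}\Z^2$. For small $\ep$, a.s.\ for all large $j$, this event occurs about each lattice point near $K_0$ at some scale $e^{-n}$ with $j_1+1\leq n\leq j_2-4$. Consequently,
\begin{equation}\label{eqn-separate}
\parbox{.85\textwidth}{if the arms of a star $z\in K_0$ all leave $B_{e^{-j}}(z)$, then each of them has a point in $A_{j_1,j_2}(z)$ at Euclidean distance at least $10r$ from the other arms and from $\bdy A_{j_1,j_2}(z)$.}
\end{equation}

Given a chart, a cyclic order, an integer $j_0$, and a rational disk of diameter less than $e^{-j_0}$, let $\nu$ be the restriction of $\mu$ to the points $z\in\Sigma$ of this disk with the following properties. The arms of $z$ have this cyclic order, $|z-x_i|>e^{-j_0}$ for each $i$, and~\eqref{eqn-avoid} holds for all $j\geq j_0$. Set $\nu=0$ unless~\eqref{eqn-separate} and Lemma~\ref{lem-reg} hold near $K_0$ from $j_0$ on. By countability, there are deterministic choices for which $\nu\neq0$ with positive probability. Relabelling the $x_i$ gives the required cyclic order.
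\medskip

\noindent\textit{Step 3: perturbing the field.}
For a pair $(z,z')$ of depth $j$, let $\rho_j:=e^{-4\zeta j}S_j(z')$. We define $\rho$ using the smallest depth. Lemma~\ref{lem-reg}(ii) gives $\rho\leq D(z,z')$ a.e. For $u=(u_1,\dots,u_k)\in(r\Z^2)^k$, let $\mcl T_u(z,z')$ be the following event.
\begin{itemize}
\item The disks $\ol{B_{3r}(u_i)}$ are disjoint and lie in $A_{j_1,j_2}(z)$.
\item For each $i$, every geodesic from $z$ to $x_i$ meets $B_r(u_i)$ and avoids the other $k-1$ closed disks. Every geodesic from $z'$ to $x_i$ avoids all $k$ closed disks.
\item The distance across each $A_{j_3-1,j_3}(u_i)$ exceeds $\rho_j$, and $S_{j_2}(z)<e^{2\zeta j}S_j(z)$.
\end{itemize}
These conditions are open in $(z,z')$. By~\eqref{eqn-avoid},~\eqref{eqn-separate}, and Lemma~\ref{lem-reg}, $\nu\otimes\nu$-a.e.\ pair of depth $j$ satisfies $\mcl T_u$ for some $u$. For given $z$ there are $O(e^{4kaj})$ possible values of $u$.

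Fix $z,z',u$, and a set $I$ of $F$ coordinates on which $\pi$ is invertible. For $i\in I$, let $\phi_i$ be a rescaled copy of a fixed bump function, with values in $[0,1]$, equal to $1$ on $B_{er}(u_i)$ and supported in $B_{3r}(u_i)$. Write $h=h^\perp+\sum_{i\in I}\tau_i\phi_i$, where the $\tau_i$ are independent Gaussians of fixed variance, independent of $h^\perp$. Condition on $h^\perp$, which determines $\rho_j$.

Suppose that $\mcl T_u$ holds for two values $\tau$ and $\tau'$. Use the geodesics for each value as competitors for the other. This shows that $\Phi(z')$ is the same for both values, as is $\Phi_i(z)$ for $i\notin I$. It also shows that for $i\in I$ the two values of $\Phi_i(z)$ differ by at least $(1-e^{-\xi|\tau_i-\tau_i'|})\rho_j$. So when $\delta/\rho_j$ is small, the set of $\tau$ for which both $\mcl T_u$ and the constraint in~\eqref{eqn-trans} hold has diameter $O(\delta/\rho_j)$. In all cases,
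\begin{equation}\label{eqn-anti}
\P\big[\mcl T_u(z,z'),\ |\pi(\Phi(z)-\Phi(z'))-v|<\delta\ \big|\ h^\perp\big]\leq C(\delta/\rho_j)^F .
\end{equation}

\noindent\textit{Step 4: conclusion.}
On $\mcl T_u$,~\eqref{eqn-split} gives
\[
W_{0,m}(z)W_{0,m}(z')\rho_j^{-s}\leq e^{2j+(6s\zeta+4a)j}\,\widehat W_j(z)\,W_{j_2,m}(z)W_{j,m}(z'),
\]
and the right side is determined by $h^\perp$. Apply~\eqref{eqn-anti}, then~\eqref{eqn-two-disk} and~\eqref{eqn-outer}. Sum over $u$, integrate over the pairs of depth $j$, and use~\eqref{eqn-lsc}. We find that these pairs contribute at most
\[
C\delta^F\exp\big(\big[(6s+4k+4)\zeta+9\psi/8-2\lambda\big]j\big)\leq C\delta^Fe^{-\psi j/8}
\]
to the left side of~\eqref{eqn-trans}. Now sum over $j$.
\end{proof}

\subsection{Proof of~\eqref{eqn-stars}}

Consider a $3$-chart and let $\pi$ be the quotient of $\R^3$ by the constant vectors. We claim that $\pi\circ\Phi$ is at most two-to-one on $\Sigma$; compare~\cite[Section 3.1]{gwynne}.

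Suppose that $z\neq z'$ have the same image, and that the $i$th arm of $z$ meets the $j$th arm of $z'$ at $y$, with $i\ne j$. Exchanging the arms at $y$ gives paths from $z$ to $x_j$ and from $z'$ to $x_i$, of total length $\Phi_i(z)+\Phi_j(z')=\Phi_j(z)+\Phi_i(z')$. So both are geodesics, which forces $y=z$ and $y=z'$. This is impossible. Hence three points with the same image, together with the three trees formed by their arms, would give a planar graph with a $K_{3,3}$ minor. This proves the claim.

If $s_3>2$, then Proposition~\ref{prop-trans} with $s\in(2,s_3)$, Fatou's lemma, and Lemma~\ref{lem-slice} give fibers of positive dimension. So $s_3\leq2$, and $s_3=2$ by the lower bound in~\cite{bgh}. Every point is a $1$-star. The strict inequalities follow from Corollary~\ref{cor-strict}.\qed

\section{From stars to networks}\label{sec-network}

Let $G$ be a finite directed acyclic graph with one source and one sink. Label the edges at the source $e_1,\dots,e_k$ and those at the sink $e'_1,\dots,e'_l$. Let $\mcl C$ be the space of circulations (divergence-free flows) on $G$, and let $F:=\dim\mcl C$. Every circulation is a linear combination of directed source-to-sink paths, with coefficients summing to zero. Given a $k$-chart $(B,\Sigma,\Phi)$ and an $l$-chart $(B',\Sigma',\Phi')$, define a Lipschitz map $\Lambda:\Sigma\times\Sigma'\to\mcl C^*\cong\R^F$ by
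\[
\Lambda(z,w)(\omega):=\sum_i\omega(e_i)\Phi_i(z)+\sum_j\omega(e_j')\Phi'_j(w),\qquad\omega\in\mcl C .
\]
We will show that $N(G)$ behaves like a typical fiber of $\Lambda$.

\subsection{Networks lie in typical fibers}

\begin{prop}\label{prop-upper}
There is a countable family of tuples, each consisting of a graph $G$, two charts, a random vector $V\in\mcl C^*$, and an event $\mcl E$, with the following properties.
\begin{enumerate}[(i)]
\item If $\mcl N\subset\mcl C^*$ is a Lebesgue-null set determined by $h|_{B\cup B'}$, then $\P[\mcl E,\,V\in\mcl N]=0$.
\item Almost surely, for every $G$, each pair in $N(G)$ lies in $\Lambda^{-1}(V)$ for some tuple with graph $G$ whose event $\mcl E$ occurs.
\end{enumerate}
\end{prop}
\begin{proof}
In a tuple, the coordinates of $V$ are rational linear combinations of distances between rational points. The tuple also specifies functions $\phi_1,\dots,\phi_F\in\mcl D$ which vanish on $B\cup B'$. The map $\tau\mapsto V(h+\sum_a\tau_a\phi_a)$ is locally Lipschitz. Let $\mcl E$ be the event that it has an invertible derivative at $0$. For fixed $h$, the set $\mcl N$ does not depend on $\tau$. By the area formula, the set of $\tau$ for which $\mcl E\cap\{V\in\mcl N\}$ holds for the perturbed field is null. Fubini's theorem and absolute continuity give (i).

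In the same way, Rademacher's theorem shows that each distance between rational points is a.s.\ differentiable at $\tau=0$. It is bounded above by the length of a fixed $D$-geodesic $P$, with equality at $0$. So its partial derivatives are $\xi\int_P\phi_a$.

Now let $(z,w)\in N(G)$. Choose rational disks $B\ni z$ and $B'\ni w$ so small that each edge has a point outside $\ol B\cup\ol{B'}$. Let $P_i$ parametrize $e_i$ and let $t$ be small. Choose rational points $x_i$ near $P_i(t)$ and $a_i$ near $P_i(t/4)$. Choose $y_j$ and $b_j$ similarly at $w$. As in Section~\ref{sec-trans}, the $x_i$ and the $y_j$ give charts containing $z$ and $w$.

Let $\Gamma$ be a geodesic from $z$ to $w$ which uses $e_i$ and $e_j'$. By Theorem~\ref{thm-bk}, the geodesic from $a_i$ to $b_j$ agrees with $\Gamma$ outside $B\cup B'$. It passes through $P_i(t/2)$, as do the geodesics from $z$ and $a_i$ to $x_i$, which stay in $B$. The same holds at $w$. Therefore
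\[
D(z,w)=\Phi_i(z)+\Phi_j'(w)-V_\Gamma,\quad\text{where}\quad V_\Gamma:=D(a_i,x_i)+D(b_j,y_j)-D(a_i,b_j).
\]
Fix a spanning tree of $G$, with fundamental cycles $\omega_1,\dots,\omega_F$. Write $\omega_a=\sum_\Gamma\kappa_{a,\Gamma}\Gamma$ with rational coefficients summing to zero, and set $V(\omega_a):=\sum_\Gamma\kappa_{a,\Gamma}V_\Gamma$. Then $\Lambda(z,w)=V$. Let $\phi_a\geq0$ be non-zero somewhere on the $a$th edge outside the tree, and zero on all other edges and on $B\cup B'$. The derivative of $V$ is then diagonal and invertible, so $\mcl E$ occurs.
\end{proof}

\subsection{Building a network from two stars}

\begin{prop}\label{prop-lower}
Let $G$ be admissible, with a fixed planar embedding, and let $t\geq0$. Suppose that with positive probability there are distinct points $z_0\in\Sigma$ and $w_0\in\Sigma'$, whose arms have the cyclic orders of the embedding, such that for each neighborhood $O$ of $(z_0,w_0)$ the set
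\begin{equation}\label{eqn-rich}
\{v\in\mcl C^*:\Lambda^{-1}(v)\cap O\text{ is non-empty and has dimension at least }t\}
\end{equation}
has positive Lebesgue measure. Then a.s.\ $G$ occurs and $\dim N(G)\geq t$. If $l=1$ and the hypothesis holds with $\Sigma'$ replaced by $\{0\}$, then the conclusion holds for $\{z:(z,0)\in N(G)\}$.
\end{prop}

We draw $G$ in the plane and raise the field away from the drawing. A related use of tubes to guide geodesics appears in~\cite{gm-uniqueness,bk}.

\begin{proof}
\noindent\textit{Step 1: drawing the graph.}
Since the cyclic orders agree, short initial segments of the arms of $z_0$ and $w_0$ extend to an embedded copy $X$ of $G$. Any two points of a connected open set are joined in it by a piecewise geodesic arc. So, as for polygonal embeddings, we can take the edges of $X$ to be piecewise geodesic.

Form $Y$ by adding small disjoint closed $D$-balls to $X$. There is one about $z_0$ and one about $w_0$. The others create one gate on each of the $k+l$ initial segments and one gate on each remaining edge. On each edge $e$ place a bump function $\chi_e\in\mcl D$, $\chi_e\geq0$, which is non-zero somewhere on $e$. We require it to vanish on the other edges, on the initial segments, and near all balls and gates.

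Assign times to the vertices which increase by a large amount along each edge. We can choose $\tau_e^0>0$ so that, for the field $h+\sum_e\tau_e^0\chi_e$, the length of each edge is its time increment. For this field, the shortest paths in $Y$ from $z_0$ to $w_0$ are exactly the directed paths of $X$. The balls give no other shortest paths, because the segments of $X$ which they could replace are unique geodesics.

Let $U\supset Y$ be a large disk. Choose $\phi_n\in\mcl D$, $\phi_n\geq 0$, with $\phi_n\leq nD(\cdot,Y)\leq\phi_n+1$ on $U$. Put
\[
h_{n,\tau}:=h+\phi_n+\sum_e\tau_e\chi_e .
\]

\noindent\textit{Step 2: geodesics follow the drawing.}
Let $n\to\infty$, $\tau\to\tau^0$, and $(z,w)\to(z_0,w_0)$. The geodesics from $z$ to $w$ for $h_{n,\tau}$ are asymptotically no longer than a directed path of $X$. So they stay near $Y$, and their subsequential limits are directed paths. By Lemma~\ref{lem-gate} and compactness, there are neighborhoods $O$ of $(z_0,w_0)$ and $O'$ of $\tau^0$ such that the following holds for all large $n$. For $(z,w)\in O$ and $\tau\in O'$, each geodesic from $z$ to $w$ stays close to a directed path and traverses the cores of its gates in order.

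Let $m_i$ be the gate center on the $i$th arm of $z_0$. If $z\in\Sigma$ is close to $z_0$, then by Theorem~\ref{thm-bk}(a) its $i$th arm joins that of $z_0$ inside the ball about $z_0$ and follows it past $m_i$. The added functions are non-negative and vanish along this route. So for $h_{n,\tau}$ it is still the unique geodesic from $z$ to $m_i$, and has length $\Phi_i(z)-D(m_i,x_i)$. The same holds at $w_0$.
\medskip

\noindent\textit{Step 3: equalizing the lengths.}
For a directed path $\Gamma$ using $e_i$ and $e_j'$, let $L_\Gamma$ be the least $D_{h_{n,\tau}}$-length of a path from $z$ to $w$ through the gate centers of $\Gamma$, in order. Only two directed routes pass through each interior vertex, and they share one of its three edges. Assign the distance between the gate centers on either side of the vertex along each route to the edge which is not shared. In this way we can write
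\[
L_\Gamma=\Phi_i(z)+\Phi_j'(w)+\sum_{e\in\Gamma}\ell_e^n(\tau),
\]
where the $\ell_e^n$ are Lipschitz functions which do not depend on $(z,w)$. Thus all of the $L_\Gamma$ are equal if and only if $\Lambda(z,w)=V_n(\tau)$, where $V_n(\tau)(\omega):=-\sum_e\omega(e)\ell_e^n(\tau)$.

Suppose this equation holds and $h_{n,\tau}$ satisfies Theorem~\ref{thm-bk}(b). The latter is a.s.\ true for a.e.\ $\tau$, simultaneously for all choices of functions in $\mcl D$. Then each directed path $\Gamma$ gives exactly one geodesic from $z$ to $w$, and there are no others. At an interior vertex, the two gate-to-gate segments overlap in a non-trivial interval and then separate for good, so they form a tripod. Pieces belonging to different vertices meet only at shared gate centers, since they either lie on a common geodesic or stay close to disjoint parts of $X$. Hence $(z,w)\in N(G)$ for $h_{n,\tau}$.

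After shrinking $O'$, the route along $X$ between consecutive gates is the shortest route in $Y$ for all $\tau\in O'$. By Lemma~\ref{lem-gate}, $V_n$ therefore converges uniformly on $O'$ to the map $V$ obtained by measuring lengths along $X$. We have $V(\tau^0)=\Lambda(z_0,w_0)$. The length of $e$ has positive derivative in $\tau_e$. So if we freeze $\tau_e$ on a spanning tree, then $V$ is a local diffeomorphism in the other $F$ variables. By Brouwer's theorem, we can fix $n$ and shrink $O$ so that, for all frozen values near those of $\tau^0$, the image of $V_n$ contains $\Lambda(O)$.

Lipschitz maps of $\R^F$ send null sets to null sets. By Fubini's theorem, the $\tau\in O'$ for which $V_n(\tau)$ belongs to~\eqref{eqn-rich} thus form a set of positive measure. For a.e.\ such $\tau$, the conclusion of the proposition holds for $h_{n,\tau}$. There are countably many choices of $\phi_n$ and $(\chi_e)$. So for some deterministic $\phi\in C_c^\infty(\C)$ the conclusion holds for $h+\phi$ with positive probability. By absolute continuity and ergodicity under translations, it holds a.s.\ for $h$. For the last statement we keep $w=w_0=0$ and use ergodicity under dilations.
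\end{proof}

\subsection{Proofs of Theorems~\ref{thm-cut} and~\ref{thm-network}}

We use Eilenberg's inequality~\cite[2.10.25]{federer}. If a Lipschitz map sends a separable metric space of dimension $s$ to $\R^F$, then a.e.\ fiber is empty if $s<F$, and has dimension at most $s-F$ otherwise.

\begin{proof}[Proof of Theorem~\ref{thm-network}]
\noindent\textit{Step 1: upper bounds and excluded graphs.}
By the Minkowski dimension bound in Proposition~\ref{prop-dim}, $\dim(\Sigma\times\Sigma')\leq s_k+s_l$. Suppose that $G$ occurs with positive probability. Proposition~\ref{prop-upper} and Eilenberg's inequality give $F\leq s_k+s_l$ and $\dim N(G)\leq s_k+s_l-F$.

Proposition~\ref{prop-upper} also shows that, for some charts, the image of $\Lambda$ has positive measure with positive probability. A cycle which avoids both endpoints is annihilated by every $\Lambda(z,w)$, so there is no such cycle. Together with Corollary~\ref{cor-strict}, this shows that $G$ is admissible.

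The circulations which avoid the sink form a space of dimension $k-c$, on which $\Lambda(z,w)$ depends only on $z$. Hence $k-c\leq s_k$. If $k\geq4$, then $s_k<2$, so $l\geq c\geq k-1\geq3$. It follows that
\[
(k-1)+(l-c)=F\leq s_k+s_l<4 .
\]
So the type is $(4,3,3)$, in which case $s_4\geq1$, or $(4,4,4)$, in which case $s_4\geq3/2$.
\medskip

\noindent\textit{Step 2: lower bounds for $c\geq2$.}
We may translate the charts so that $\ol B\cap\ol{B'}=\emptyset$. The hypothesis of Proposition~\ref{prop-lower} concerns only $h|_B$ and $h|_{B'}$. By absolute continuity, it suffices to verify it when these come from independent fields.

Let $G$ be one of the graphs asserted to occur. By~\eqref{eqn-stars} and the hypotheses on $s_4$, for all $s<s_k$ and $s'<s_l$ close enough to these values,
\[
s>\max\{1,k-c\},\qquad s'>\max\{1,l-c\},\qquad t:=s+s'-F>0 .
\]
Let $(\nu,\rho)$ and $(\nu',\rho')$ be independent and given by Proposition~\ref{prop-trans} for $(k,s)$ and $(l,s')$. We claim that
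\begin{equation}\label{eqn-energy}
\E\iint\frac{\1\{|\Lambda(z,w)-\Lambda(z',w')|<\delta\}}{(D(z,z')+D(w,w'))^t}\,d(\nu\otimes\nu')\,d(\nu\otimes\nu')\leq C\delta^F .
\end{equation}
On $\{\rho(z,z')\geq\rho'(w,w')\}$, the reciprocal of the denominator is at most
\[
\rho^{-t}\leq\rho^{\,k-1-s}(\rho')^{\,l-c-s'} .
\]
As a linear function of $\Phi$, the map $\Lambda$ has rank $k-1$. Its restriction to the circulations which avoid the source depends only on $\Phi'$, and has rank $l-c$. First apply~\eqref{eqn-trans} to $(z,z')$ with rank $k-1$, conditionally on the second field and $\nu'$, and with $v$ depending on $(w,w')$. Then apply it to $(w,w')$ with rank $l-c$. This gives the bound $C\delta^{k-1+l-c}=C\delta^F$. The case $\rho<\rho'$ is symmetric, so~\eqref{eqn-energy} holds.

By Fatou's lemma and Lemma~\ref{lem-slice}, $\nu\otimes\nu'$-a.e.\ $(z_0,w_0)$ satisfies the hypothesis of Proposition~\ref{prop-lower}. Now let $s\uparrow s_k$ and $s'\uparrow s_l$.
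\medskip

\noindent\textit{Step 3: lower bounds for $c=1$.}
In this case $\Lambda$ can be identified with $(\pi\Phi(z),\pi\Phi'(w))$, where $\pi$ is the quotient by the constant vectors. Its fibers are products, and the dimension of a product is at least the sum of the dimensions. So we can treat the two independent ends separately.

For $k\in\{1,2\}$ and $1<s<s_k$, Proposition~\ref{prop-trans} and Lemma~\ref{lem-slice} give points near which a positive-measure set of fibers of $\pi\circ\Phi$ has dimension at least $s-(k-1)$. For $k=3$ we only need non-empty fibers, as $s_3-2=0$. The graph of type $(3,1,1)$ occurs, so by Step 1 there is a chart for which $\pi\Phi(\Sigma)$ has positive area with positive probability. By the Lindel\"of property, some $z_0\in\Sigma$ then has no neighborhood with null image. Relabelling gives the required cyclic order. Proposition~\ref{prop-lower} now yields~\eqref{eqn-main}.
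\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-cut}]
The set in question is $\{z:(z,0)\in N(G)\}$, where $G$ has type $(2,1,1)$. Proposition~\ref{prop-upper} and Eilenberg's inequality on $\Sigma\times\{0\}$ show that its dimension is at most $s_2-1$. Step 3 above and the last statement of Proposition~\ref{prop-lower} give the matching lower bound. The strict inequalities follow from~\eqref{eqn-stars}.
\end{proof}

\section{Four disjoint geodesics for small $\gamma$}\label{sec-small}

\begin{prop}\label{prop-small}
Fix $k\geq4$ and $\ep>0$, and consider the pattern with $k$ vertices and no edges. If $\gamma$ is small enough, then $\P[E_{0,n}]\geq e^{-\ep n}$ for infinitely many $n$.
\end{prop}

Kavvadias~\cite[Theorem 1.7]{kavvadias} proved that, after multiplication by a deterministic constant depending on $\gamma$, the metric $D$ converges in probability to the Euclidean metric as $\gamma\to0$, locally uniformly. We use this normalization. We have $\xi\to0$, and comparing $D(0,1)$ with $D(0,1/2)$ shows that $\xi Q\to1$.

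\begin{proof}[Proof of Theorem~\ref{thm-small}]
For small $\gamma$, the bound $\P[S_n<e^{-(\xi Q+\ep)n}]\leq e^{-\ep^2n/(2\xi^2)}$ is negligible compared with $e^{-\ep n}$. So Proposition~\ref{prop-small} gives $\psi(s)\geq2-\ep-(\xi Q+\ep)s$ for $s\geq0$. By Proposition~\ref{prop-dim} and~\eqref{eqn-stars}, $s_4\to2$ as $\gamma\to0$. Now apply Theorem~\ref{thm-network}.
\end{proof}

Even if the metric is nearly Euclidean at every scale, the directions of the arms can drift and eventually collide. We do not control this drift. Instead, we show that one arm follows some deterministic slow spiral with fairly large probability, and place the other arms in rotated copies of that spiral.

\subsection{One slowly turning arm}

Let $\frk c(z,r):=r^{\xi Q-1}e^{\xi h_r(z)}$. For a function $f$, set
\[
D^{z,r}(u,v):=\frac{D(z+ru,z+rv)}{r\,\frk c(z,r)},\qquad f^{z,r}(u):=\frac{f(z+ru)-f(z)}{r\,\frk c(z,r)} .
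\]
Let $\mcl G_n=\mcl G_n(\eta)$ be the event that there exist a point $x_0$ with $|x_0|>10$ and unit vectors $\mathbf e_i$ such that, with $f:=D(x_0,\cdot)$, the following holds. For each integer $i\in[-3,n+3]$ and all $u,v\in B_{100}$, with $r=e^{-i}$,
\begin{gather}
\big|D^{0,r}(u,v)-|u-v|\big|\leq\eta,\qquad D^{0,r}(u,v)\leq|u-v|^{1/2}\ \text{ if }|u-v|\leq1/2,\label{eqn-flat}\\
|f^{0,r}(u)+\mathbf e_i\cdot u|\leq\eta .\label{eqn-straight}
\end{gather}

\begin{lem}\label{lem-one-arm}
Fix $\ep,\eta>0$. If $\gamma$ is small enough, then $\P[\mcl G_n]\geq e^{-\ep n}$ for infinitely many $n$.
\end{lem}
\begin{proof}
We choose a small $\eta_1$, then a large $M$, then a small $\eta_2$, and finally $\gamma$. A \emph{node} is a pair $(y,r)$. Its \emph{children} are the nodes $(y',r/M)$ with $y'\in(y+(100r/M)\Z^2)\cap B_{r/8}(y)$. Call a node \emph{good} if the following two conditions hold.
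\begin{itemize}
\item The internal metric of $D^{y,r}$ on $B_{10}$ is within $\eta_2$ of the Euclidean metric on $B_5$, and is at most $|u-v|^{2/3}$ there when $|u-v|\leq1/2$.
\item $|\frk c(z,r')/\frk c(y,r)-1|\leq\eta_2$ for all $z\in B_r(y)$ and $r'\in[r/M^2,r]$.
\end{itemize}
This event is determined by $h|_{B_{10r}(y)}$ modulo constants. By Lemma~\ref{lem-holder}, its probability tends to one as $\gamma\to0$. When it occurs, the internal metric equals $D^{y,r}$ on $\ol{B_1}$.

A node is \emph{$0$-robust} if it is good. It is \emph{$N$-robust} if it is good and at least $3/4$ of its children are $(N-1)$-robust. Most pairs of children are far apart relative to their size. So the variance of the proportion of $(N-1)$-robust children tends to zero as $M\to\infty$, uniformly in $N$ and $\gamma$. By Chebyshev's inequality and induction, a node is $N$-robust with probability at least $7/8$, for every $N$.

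Fix the root $(0,400e^3M)$ and a point $x_0$ far from it, and let $f:=D(x_0,\cdot)$. Call a node \emph{straight} if, on $\ol{B_1}$, $f^{y,r}$ is within $\eta_1$ of $u\mapsto-\mathbf e\cdot u$ for some unit vector $\mathbf e$. At a good node, $f^{y,r}$ is within $\eta_2$ of
\[
g(u):=\min_{|v|=1}\big(f^{y,r}(v)+|u-v|\big).
\]
We have $|\nabla g|=1$ a.e., and $g(u)-|u|^2$ is concave on $B_{1/2}$. So $\nabla g$ has total variation $O(1)$ there. By the Poincar\'e inequality, the mean oscillation of $\nabla g$ on the disk of a child is $O(1/M)$ on average over the children. Since $g$ is Lipschitz, it follows that at least half of the children of a good node are straight.

Suppose a node is both good and straight. Along a minimizing segment from a point of $B_{1/2}$ to the unit circle, $g$ decreases at unit rate. So this segment has direction $\mathbf e+O(\eta_1^{1/2})$. Hence $\nabla g=-\mathbf e+O(\eta_1^{1/2})$ a.e.\ on $B_{1/2}$. It follows that~\eqref{eqn-flat} and~\eqref{eqn-straight} hold at each center in $B_{r/4}(y)$ and each scale in $[r/(400M),r/400]$.

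If the root is $N$-robust, then at least $(\alpha M^2)^N$ nodes of generation $N$ are good and straight, along with all of their ancestors other than the root. Here $\alpha>0$ is universal. The disks $B_{r/4}(y)$ of these nodes are disjoint, lie in those of their ancestors, and have total area at least $\alpha^N$. At each of their points, the translate of $\mcl G_n$ occurs with $n=\lfloor N\log M\rfloor-6$. By translation invariance, $\P[\mcl G_n]\geq\alpha^N/(CM^2)$. This suffices if $M$ is large.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-small}}

Let $\beta:=1/k$ and $\kappa:=\beta/10$. Choose $\delta>0$ with $(1-\delta)^3>\cos\beta$, and an integer $L$ with $e^{-L}<\delta/2$. Below, constants $C$ depend only on $k$. We take $\ep$ small, then $\eta$ small, then $\gamma$ small, and let $n$ be large and as in Lemma~\ref{lem-one-arm}.

Put $\frk c_i:=\frk c(0,e^{-i})$, and $\frk c(u):=\frk c_i$ for $e^{-i-1}<|u|\leq e^{-i}$. Comparing consecutive scales shows that on $\mcl G_n$,
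\begin{equation}\label{eqn-slow}
|\frk c_{i+1}/\frk c_i-1|\leq C\eta,\qquad-3\leq i\leq n+2,
\end{equation}
and also $|\mathbf e_{i+1}-\mathbf e_i|\leq C\eta$.

Call a point $u$ with $e^{-n}\leq|u|\leq e$ \emph{safe} for a length metric if its distance to $\bdy B_{\kappa|u|}(u)$ is at least $(1-\delta)\kappa|u|\frk c(u)$. If~\eqref{eqn-slow} holds and all such points are safe for $\widetilde D$, then
\begin{equation}\label{eqn-safe}
\widetilde D\big(u,\ol{B_{e^{-n}}}\big)\geq(1-\delta)^3\,\frk c(u)|u|,\qquad e^{L-n}\leq|u|\leq e .
\end{equation}
To see this, follow a path from its last visit to $\bdy B_{|u|}$, cutting it at its successive exits from the disks $B_{\kappa|v|}(v)$, until a cut point lies in $B_{\delta|u|}$. The radii of these disks sum to at least $(1-\delta)|u|$, and $\frk c(v)\geq(1-\delta)\frk c(u)$ at their centers.
\medskip

\noindent\textit{Step 1: a deterministic spiral.}
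For a $1$-Lipschitz function $\theta:\R\to\R$, define the strips
\[
\mcl W^b:=\{e^{-t+i\vartheta}:|\vartheta-\theta(t)|<b\beta\}.
\]
Let $\mcl A(\theta)$ be the event that the following is true.
\begin{itemize}
\item \eqref{eqn-slow} holds, and all points of $\mcl W^2$ with $e^{-n}\leq|u|\leq e$ are safe for $D$.
\item There is a path in $\mcl W^1$ from a point $x\in\bdy B_1$ to $\bdy B_{e^{-n}}$, whose length $T$ has the following property. Each path in $\ol{\mcl W^2\cap B_e}$ from $x$ to a point $u\in\bdy(\mcl W^2\cap B_e)$ with $|u|\geq e^{L-n}$ has length at least $T-\frk c(u)|u|\cos\beta$.
\end{itemize}
This event is determined by $h|_{\mcl W^3}$ and the circle averages about $0$.

Suppose that $\mcl G_n$ occurs and that, for each $i$, $\theta$ is within $\beta/10$ of $\arg\mathbf e_i$ on $[i,i+1]$. We claim that $\mcl A(\theta)$ occurs. Safety follows from~\eqref{eqn-flat}. A point $u$ on a geodesic from $0$ to $x_0$ satisfies $f(0)-f(u)=D(0,u)$. So at each of our scales it makes an angle $O(\eta^{1/2})$ with $\mathbf e_i$, and lies in $\mcl W^1$. Follow this geodesic inwards from its first point $x$ on $\bdy B_1$. Then $T\leq f(0)-f(x)$. For $u\in\bdy\mcl W^2$, the angle between $u$ and $\mathbf e_i$ is at least $1.9\beta$, so~\eqref{eqn-straight} gives
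\[
D(x,u)\geq f(u)-f(x)\geq T+f(u)-f(0)\geq T-\frk c(u)|u|\cos\beta .
\]
For $|u|=e$ the required lower bound is negative. This proves the claim.

Since $|\mathbf e_{i+1}-\mathbf e_i|\leq C\eta$, a suitable $\theta$ can always be found in a deterministic family of at most $Ce^{C\eta n}$ piecewise linear functions. Hence $\P[\mcl A(\theta)]\geq e^{-2\ep n}$ for some deterministic $\theta$, which we now fix.
\medskip

\noindent\textit{Step 2: rotating the spiral.}
Let $\mcl A_1,\dots,\mcl A_k$ and $\mcl W_1^b,\dots,\mcl W_k^b$ be the rotations of $\mcl A(\theta)$ and $\mcl W^b$ by multiples of $2\pi/k$. Since $6\beta<2\pi/k$, the strips $\mcl W_j^3$ are separated by gaps of fixed angle. Condition on the circle averages about $0$. The rest of the field is an independent, rotation-invariant Gaussian field. Its Cameron--Martin space consists of the finite-energy functions with mean zero on each circle about $0$.

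Given such a function, multiply it by an angular cutoff which equals $1$ on $\mcl W_1^3$ and $0$ on the other strips. Then restore the zero means using an angular bump supported in a gap. Both cutoffs follow the spiral. By the Poincar\'e inequality on circles, this operation increases the Dirichlet norm by a factor of at most $C$. By duality, $\operatorname{Var}X\leq C\operatorname{Var}(X+X')$ whenever $X$ and $X'$ are linear functionals of the rest of the field on $\mcl W_1^3$ and on the other strips, respectively. So their correlation is at most some $\varrho<1$ which depends only on $k$.

Under this condition, Borell's reverse hypercontractive inequality~\cite{borell} gives $\P[\mcl A\cap\mcl A']\geq(\P[\mcl A]\P[\mcl A'])^{1/(1-\varrho)}$ for events determined by the two Gaussian families. The events $\mcl A_j$ have equal conditional probabilities. Applying the inequality $k-1$ times, and then Jensen's inequality, we get
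\begin{equation}\label{eqn-all}
\P[\mcl A_1\cap\dots\cap\mcl A_k]\geq e^{-C\ep n}.
\end{equation}

\noindent\textit{Step 3: removing shortcuts between the strips.}
Let $\mcl D'\subset C_c^\infty(\C)$ be a countable $\mathbb Q$-linear space which is dense for the Dirichlet norm. The functional $\inf\{\|\phi\|_\nabla:\phi\in\mcl D',\ h-\phi\in\mcl G_n\}$ is $1$-Lipschitz along $\mcl D'$, so its truncations satisfy the Gaussian concentration inequality. It vanishes with probability at least $e^{-\ep n}$. By~\eqref{eqn-all}, with probability at least $e^{-C\ep n}$ all of the $\mcl A_j$ occur and $h-\phi\in\mcl G_n$ for some $\phi\in\mcl D'$ with $\|\phi\|_\nabla^2\leq C\ep n$. We work on this event.

Let $a_i$ be the Dirichlet norm of $\phi$ on $A_{i-2,i+3}$, and rescale by $e^i$. Apply Lemma~\ref{lem-sobolev}. On the rescaled $A_{i-1,i+2}$, the function $\phi$ is within $C_1a_i$ of its average over the unit circle, outside finitely many disks whose diameters have square roots summing to at most $\delta\kappa/100$. Here $C_1$ depends only on $k$. By~\eqref{eqn-flat} for $h-\phi$, these disks have total diameter at most $\delta\kappa/100$ in the rescaled metric of $h-\phi$. So for $e^{-i-1}<|u|\leq e^{-i}$, any path from $u$ to $\bdy B_{\kappa|u|}(u)$ has length at least $\kappa|u|e^i-\eta-\delta\kappa/100$ outside the disks, in that metric. By Weyl scaling,
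\[
D(u,\bdy B_{\kappa|u|}(u))\geq e^{-\xi C_1a_i}(1-\delta/2)\,\kappa|u|\,\frk c(u).
\]

Let $b_i:=\lfloor C_1a_i\rfloor$ for $-1\leq i\leq n$. Fix smooth functions $\chi_i\geq0$ with Dirichlet norm at most $C$, which are supported in $A_{i-2,i+3}\setminus\bigcup_j\mcl W_j^1$ and equal to $1$ on $A_{i-1,i+2}\setminus\bigcup_j\mcl W_j^{3/2}$. Put $\chi:=\sum_ib_i\chi_i$. Keeping the numbers $\frk c(u)$ of $h$, all points are safe for $D_{h+\chi}$. In $\mcl W_j^2$ this follows from $\mcl A_j$ and $\chi\geq0$. Elsewhere it follows from the last display, since $\xi$ is small.

Let $x_j$ and $T_j$ be as in $\mcl A_j$. A shortest path for $D_{h+\chi}$ from $x_j$ to $\ol{B_{e^{-n}}}$ has length at most $T_j$. If it left $\mcl W_j^2\cap B_e$ at a point $u$ before entering $B_{e^{L-n}}$, then by~\eqref{eqn-safe} its length would be at least
\[
T_j-\frk c(u)|u|\cos\beta+(1-\delta)^3\frk c(u)|u|>T_j .
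\]
So these $k$ geodesics cross $A_{0,n-L}$ in disjoint strips, and $E_{0,n-L}$ occurs for $h+\chi$.
\medskip

\noindent\textit{Step 4: conclusion.}
The $b_i$ are non-negative integers with $\sum_ib_i^2\leq C\ep n$. So $\|\chi\|_\nabla^2\leq C\ep n$, and there are at most $e^{C\sqrt\ep\,n}$ possibilities for $\chi$. For one of them, $\P[h+\chi\in E_{0,n-L}]\geq e^{-C\sqrt\ep\,n}$. By~\eqref{eqn-cm} and Cauchy--Schwarz,
\[
\P[E_{0,n-L}]\geq e^{-\|\chi\|_\nabla^2}\,\P[h+\chi\in E_{0,n-L}]^2\geq e^{-C\sqrt\ep\,n}.
\]
Since $\ep$ is arbitrary, the proposition follows.\qed

\appendix
\section{Appendix}

The first lemma is the Marstrand--Mattila slicing argument; see~\cite[Chapter 10]{mattila}.

\begin{lem}\label{lem-slice}
Let $m$ be a finite measure on a compact metric space $(X,d)$, let $\Lambda:X\to\R^F$ be continuous, and let $t>0$. Suppose that
\[
\liminf_{\delta\to0}\delta^{-F}\iint d(p,p')^{-t}\,\1\{|\Lambda(p)-\Lambda(p')|<\delta\}\,dm\,dm<\infty .
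\]
If $m(A)>0$, then $\dim(A\cap\Lambda^{-1}(v))\geq t$ for a set of $v$ of positive Lebesgue measure.
\end{lem}
\begin{proof}
Replace $m$ by $m|_A$. Since $d$ is bounded, the hypothesis implies that $\Lambda_*m$ has a density $g\in L^2$. Let $m_v$ be the conditional law given $\Lambda=v$. For $\Lambda_*m$-a.e.\ $v$, it is carried by $A\cap\Lambda^{-1}(v)$. By Lebesgue differentiation, the restriction of $\delta^{-F}m$ to $\{|\Lambda-v|<\delta/2\}$ converges weakly to a constant times $g(v)m_v$. By lower semicontinuity and Fatou's lemma, $\int g(v)^2\iint d^{-t}\,dm_v\,dm_v\,dv<\infty$. Now apply Frostman's criterion.
\end{proof}

\begin{lem}\label{lem-holder}
Normalize $D$ as in Section~\ref{sec-small} and fix a disk $B$. With probability tending to one as $\gamma\to0$, $D(u,v)\leq|u-v|^{2/3}$ for all $u,v\in B$ with $|u-v|\leq1/2$.
\end{lem}
\begin{proof}
With probability tending to one, some loop around $A_{0,1}$ has $D^{0,1}$-length at most $10$. Let $a=1/100$. By Lemma~\ref{lem-scales} and the Gaussian tail bound, the following holds with probability $1-O(e^{-n})$, uniformly for small $\gamma$. For each $y\in e^{-(1+a)n-3}\Z^2$ near $B$, there is a Jordan curve in $B_{e^{-n}}(y)$ which surrounds $B_{e^{-(1+a)n-1}}(y)$ and has length at most $e^{-0.9n}$.

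Assume this for all $n\geq n_0$. For $u\in B$, consider the circle $\bdy B_{100e^{-n}}(u)$ together with the segment $[u,u+1000e^{-n}]$. Cover this set by $O(e^{an})$ of the Jordan domains which meet it, and discard those contained in others. The boundaries of the remaining domains form a connected set $X_n(u)$ of total length $O(e^{-0.89n})$. This set contains a separating continuum near the circle, and comes within $3e^{-n}$ of both ends of the segment. So it meets $X_{n+1}(u)$, and it meets $X_n(v)$ if $|u-v|\leq e^{-n}$. Summing over scales gives $D(u,v)=O(|u-v|^{0.89})$ for $|u-v|\leq e^{-n_0}$. Take $n_0$ large. The other pairs are covered by the convergence to the Euclidean metric.
\end{proof}

\begin{lem}\label{lem-sobolev}
For each $\delta>0$ there exists $C>0$ with the following property. Let $\phi$ be smooth, with Dirichlet norm $a$ on $A_{-2,3}$ and mean zero on the unit circle. Then $|\phi|\leq Ca$ on $A_{-1,2}$ outside finitely many disks whose diameters have square roots summing to at most $\delta$.
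\end{lem}
\begin{proof}
We may assume $a=1$. If $y\in\ol{A_{-1,2}}$ and $\int_{B_r(y)}|\nabla\phi|^2\leq Mr^{1/2}$ for all $r\leq1/20$, then the Poincar\'e inequality, summed over dyadic radii, gives $|\phi(y)|=O(1+M^{1/2})$. So for large $C$, each point of the compact set $\{|\phi|\geq C\}\cap\ol{A_{-1,2}}$ is the center of a disk which violates this energy bound. Disjoint such disks satisfy $\sum r^{1/2}=O(1/M)$. Take $M$ large and apply the Vitali covering lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{akm} O.~Angel, B.~Kolesnik, and G.~Miermont. Stability of geodesics in the Brownian map. \emph{Ann. Probab.} 45, 2017.

\bibitem{balder} E.~J. Balder. A general approach to lower semicontinuity and lower closure in optimal control theory. \emph{SIAM J. Control Optim.} 22, 1984.

\bibitem{bgh} M.~Bhatia, E.~Gwynne, and B.~Harper. Dimension lower bounds in random geometry via Lipschitz functions. arXiv:2606.10496, 2026.

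\bibitem{bk} M.~Bhatia and K.~Kavvadias. Strong confluence of geodesics in Liouville quantum gravity. arXiv:2512.09219, 2025.

\bibitem{borell} C.~Borell. Positivity improving operators and hypercontractivity. \emph{Math. Z.} 180, 1982.

\bibitem{dauvergne} D.~Dauvergne. The 27 geodesic networks in the directed landscape. arXiv:2302.07802, 2023.

\bibitem{dddf} J.~Ding, J.~Dub\'edat, A.~Dunlap, and H.~Falconet. Tightness of Liouville first passage percolation for $\gamma\in(0,2)$. \emph{Publ. Math. IH\'ES} 132, 2020.

\bibitem{dfgps} J.~Dub\'edat, H.~Falconet, E.~Gwynne, J.~Pfeffer, and X.~Sun. Weak LQG metrics and Liouville first passage percolation. \emph{Probab. Theory Related Fields} 178, 2020.

\bibitem{federer} H.~Federer. \emph{Geometric Measure Theory}. Springer, 1969.

\bibitem{gwynne} E.~Gwynne. Geodesic networks in Liouville quantum gravity surfaces. \emph{Probab. Math. Phys.} 2, 2021. Numbering as in arXiv:2010.11260.

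\bibitem{gm-confluence} E.~Gwynne and J.~Miller. Confluence of geodesics in Liouville quantum gravity for $\gamma\in(0,2)$. \emph{Ann. Probab.} 48, 2020.

\bibitem{gm-local} E.~Gwynne and J.~Miller. Local metrics of the Gaussian free field. \emph{Ann. Inst. Fourier} 70, 2020.

\bibitem{gm-uniqueness} E.~Gwynne and J.~Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223, 2021.

\bibitem{kavvadias} K.~Kavvadias. Continuity in $\xi$ and $\xi\to\infty$ tightness of the LQG metric. arXiv:2509.15544, 2025.

\bibitem{kesten} H.~Kesten. On the number of self-avoiding walks. \emph{J. Math. Phys.} 4, 1963.

\bibitem{legall} J.-F. Le Gall. Geodesic stars in random geometry. \emph{Ann. Probab.} 50, 2022.

\bibitem{mattila} P.~Mattila. \emph{Geometry of Sets and Measures in Euclidean Spaces}. Cambridge University Press, 1995.

\bibitem{mq} J.~Miller and W.~Qian. Geodesics in the Brownian map: strong confluence and geometric structure. arXiv:2008.02242, 2020.

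\bibitem{ms-tbm} J.~Miller and S.~Sheffield. Liouville quantum gravity and the Brownian map II: geodesics and continuity of the embedding. \emph{Ann. Probab.} 49, 2021.

\end{thebibliography}

\end{document}
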